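\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}
\newcommand{\dbar}{\bar\partial}
\newcommand{\dbarb}{\bar\partial_b}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ball}{\mathbb B}
\newcommand{\Levi}{\mathcal L}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{conjecture}{Siu's Conjecture}
\newenvironment{pf}[1][Proof]{\smallskip\noindent{\bf #1:} }{\qed\medskip}

\begin{document}
\title[A counterexample to Siu's conjecture]{Weakly pseudoconvex boundaries\\ without CR functions:\\ a counterexample to Siu's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

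\maketitle

\tableofcontents

\section{Introduction}

The boundary of a smooth domain in a complex manifold is the model example of a CR manifold of hypersurface type. Near a strongly pseudoconvex point it has many local CR functions, including some that peak at the point. To make these global, one cuts them off and corrects the error by solving a $\dbarb$ equation, which is possible when $\dbarb$ has closed range. We shall ask whether global functions must exist if the rest of the boundary is only weakly pseudoconvex.

Kohn solved the $\dbar$ problem up to the boundary on weakly pseudoconvex domains in 1973 by introducing weights \cite{Kohn73}. The closed range property for $\dbarb$ on their boundaries in $\C^n$ is due to Shaw \cite{Shaw}, Boas and Shaw \cite{BoasShaw}, and Kohn \cite{Kohn86}. Nicoara \cite{Nicoara} proved it for compact, orientable, weakly pseudoconvex CR submanifolds of $\C^N$ of hypersurface type and dimension at least $5$, and Baracco \cite{Baracco} removed the restriction on the dimension; see \cite{BiardStraube} for a survey. In all of this work a strictly plurisubharmonic function is available. In \cite{Nicoara}, the embedding serves only to supply its intrinsic counterpart, a strongly CR plurisubharmonic function. Sibony \cite{Sibony} identified the obstruction to a strictly plurisubharmonic function near a pseudoconvex boundary, and showed that in its absence the domain is a modification of a Stein space.

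Much less is known without such a function. Grauert \cite{Grauert} found domains with Levi-flat boundary on which all holomorphic functions are constant, and Diederich and Forn\ae ss \cite{DF82} found a smooth pseudoconvex domain with no plurisubharmonic exhaustion. On the other hand, a single strongly pseudoconvex point can have a strong effect. Siu \cite{Siu84,Siu85} and Demailly \cite{Demailly} proved the conjecture of Grauert and Riemenschneider \cite{GR} by showing that a line bundle on a compact complex manifold is big if its curvature is semipositive everywhere and positive at one point. This says that the unit disc bundle in the dual, which is a pseudoconvex domain with a strongly pseudoconvex point, has many holomorphic functions. In 1984 Siu proposed in \cite{Siu85} that the rotational symmetry of the disc bundle should be irrelevant.

\begin{conjecture}
Let $\Omega$ be a relatively compact domain in a complex manifold whose boundary is weakly pseudoconvex everywhere and strongly pseudoconvex at a point $P$. Then some holomorphic function on $\Omega$ tends to infinity along a sequence converging to $P$.
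\end{conjecture}

\noindent Diederich and Ohsawa \cite{DO82} proved that such a domain is even holomorphically convex if it has dimension two and connected real-analytic boundary. We shall show that the conjecture is false in every higher dimension.

The example comes from a family of compact curves $C_t$ that degenerates at $t=0$ to a union of five lines. Over this family we place a flat bundle of balls whose holonomy is carried by the loops in the configuration of lines. For $t\neq0$ the ball bundle over $C_t$ is Stein. For $t=0$ each horizontal leaf is an infinite connected union of compact curves, so holomorphic functions are constant on it. Since $t$ is a global equation for the central fiber, this constancy persists to all orders in $t$, and hence on every fiber. The main work is to cut out of the bundle a smoothly bounded pseudoconvex domain that still contains the whole central fiber. The functions that survive are then removed by changing the complex structure outside the domain near one boundary point and pushing the boundary past that point.

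\begin{maintheorem}\label{main}
For every $n\geq3$ there exist a K\"ahler manifold of dimension $n$ and a relatively compact domain $\Omega$ in it, with $C^\infty$ connected boundary $M$, for which the following hold:
\begin{enumerate}
\item[(i)] $M$ is weakly pseudoconvex, and it is strongly pseudoconvex outside a finite union of compact submanifolds of real codimension two in $M$;
\item[(ii)] Every holomorphic function on $\Omega$ is constant;
\item[(iii)] Every CR function in $L^2(M)$ is constant;
\item[(iv)] The range of $\dbarb$ on functions is not closed in $L^2(M)$, in any $H^s(M)$ with $s>0$, or in $C^\infty(M)$. The same is true of $\dbar$ in $L^2(\Omega)$, $H^s(\Omega)$, and $C^\infty(\overline\Omega)$;
\item[(v)] The cohomology group $H^{0,1}(M,\dbarb)$ is non-Hausdorff and infinite dimensional with $L^2$, $H^s$, or $C^\infty$ coefficients.
\end{enumerate}
\end{maintheorem}

Parts (i) and (ii) disprove Siu's conjecture. No growth condition is imposed in (ii), the ambient manifold is K\"ahler, and the strongly pseudoconvex points are dense. Parts (iii)--(v) show that the CR plurisubharmonic function in \cite{Nicoara} cannot be replaced by strong pseudoconvexity on a dense open set, already in real dimension $5$. Our boundary is not real-analytic, and we do not decide the conjecture for real-analytic boundaries. The method also says nothing about $n=2$.

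Several ingredients are borrowed. The plurisubharmonic function built from an equivariant harmonic map is that of Diederich and Ohsawa \cite{DO85}, extended to ball bundles by Seo \cite{Seo}. The covering of a degenerate curve by a tree of rational curves goes back to Mumford \cite{Mumford}, and infinite chains of compact curves are a familiar obstruction to holomorphic convexity of covering spaces; see \cite{Napier}. Closing up a domain with a flat convex function is a device from the worm domain of \cite{DF77}. The peak function argument for (iv) is the one used by Boutet de Monvel in \cite{BdM}.

Section~\ref{defnot} fixes notation. In Section~\ref{bundle} we construct the ball bundle and study holomorphic functions near its central fiber. Section~\ref{levi} contains the Levi form estimate and the construction of a preliminary domain $\Omega_0$. In Section~\ref{hol} we enlarge $\Omega_0$ to $\Omega$, and in Section~\ref{range} we treat CR functions and the range of $\dbarb$. The last two sections serve as appendices: Section~\ref{harm} states the results on harmonic maps that we use, and Section~\ref{comp} contains one computation postponed from Section~\ref{levi}.

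\section{Definitions and Notation}\label{defnot}

For a real function $u$ and a $(1,0)$ vector $\xi$, we write $\Levi_u(\xi)=\sum u_{j\bar k}\,\xi_j\bar\xi_k$. Let $\Omega=\{\rho<0\}$ be a relatively compact domain with smooth boundary $M$, where $d\rho\neq0$ on $M$.

\begin{definition}
$M$ is weakly pseudoconvex at a point if $\Levi_\rho(\xi)\geq0$ there for all $\xi$ with $\partial\rho(\xi)=0$. It is strongly pseudoconvex if the inequality is strict for all such $\xi\ne0$.
\end{definition}

\begin{definition}
A function $f\in L^2(M)$ is CR if $\dbarb f=0$ in the sense of distributions. For $s\geq0$, we say that $\dbarb$ has closed range in $H^s(M)$ if the set of forms $\dbarb f$ with $f\in H^s$ and $\dbarb f\in H^s$ is closed in $H^s$.
\end{definition}

\noindent Closed range for $\dbar$ on $\Omega$ is defined in the same way. A one-sided neighborhood of an open set $M'\subset M$ is the intersection of $\Omega$ with a neighborhood of $M'$. We shall use Lewy's extension theorem in the following form; see \cite[Chapter VII]{BER}.

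\begin{theorem}\label{lewy}
If $M$ is strongly pseudoconvex along an open set $M'$, then on $M'$ every CR function in $L^2(M)$ is the boundary value, in the sense of distributions, of a holomorphic function on a one-sided neighborhood of $M'$.
\end{theorem}

From now on $n\geq3$ is fixed and $m=n-2$. Let $\Delta$ be the unit disc and $\ball\subset\C^m\subset\PP^m$ the unit ball, with coordinates $w=(w_1,w')$. The invariant metric of $\ball$ is
$$|\eta|_w^2=\Levi_{-\log(1-|w|^2)}(\eta)=\frac{|\eta|^2}{1-|w|^2}+\frac{|\langle\eta,w\rangle|^2}{(1-|w|^2)^2}.$$
It satisfies
\begin{equation}\label{ballineq}
|\eta|\leq|\eta|_w,\qquad \frac{|\langle\eta,w\rangle|}{1-|w|^2}\leq|\eta|_w,\qquad \frac{|\eta_1|}{1-|w_1|^2}\leq|\eta|_w,
\end{equation}
the last inequality being the Schwarz lemma for the map $w\mapsto w_1$. The group $SU(1,1)$ acts on $\Delta$ by M\"obius transformations, and it acts on $\PP^m$, preserving $\ball$, by
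$$w\longmapsto\left(\frac{\alpha w_1+\beta}{\bar\beta w_1+\bar\alpha},\ \frac{w'}{\bar\beta w_1+\bar\alpha}\right),\qquad|\alpha|^2-|\beta|^2=1.$$
The function
$$G(w,\lambda)=\log\frac{|1-w_1\bar\lambda|^2}{(1-|w|^2)(1-|\lambda|^2)},\qquad w\in\ball,\ \lambda\in\Delta,$$
is invariant under the simultaneous action on $w$ and $\lambda$. It is nonnegative and vanishes only when $w=(\lambda,0)$. Its sublevel sets in $w$ are the metric balls centered at $(\lambda,0)$. These are ellipsoids, by which we mean complex affine images of $\ball$.

\section{A Ball Bundle over a Degenerating Family of Curves}\label{bundle}

Take linear forms $L_1,\dots,L_5$ defining five lines in general position in $\PP^2$. Let $Q$ be a quintic that meets these lines transversally and misses their ten points of intersection. After multiplying $Q$ by a small constant, the set
$$S=\{(x,t)\in\PP^2\times\C\ :\ L_1(x)\cdots L_5(x)=t\,Q(x),\ |t|<2\}$$
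is a smooth K\"ahler surface with the following standard properties. The function $t$ is proper. Its zero divisor is the reduced union $B$ of the five lines. On $S^*=S\setminus B$ it is a submersion, whose fibers $C_t$ are connected compact Riemann surfaces. Finally, $S$ retracts by deformation onto $B$, and $\pi_1(C_t)\to\pi_1(S)$ is onto, since $C_t$ arises from $B$ by smoothing the nodes.

The group $\pi_1(S)=\pi_1(B)$ is free of rank $10-5+1=6$. Let $R=\Delta/\Gamma$ be a compact Riemann surface of genus two. As $\Gamma$ has four generators, there is a surjective homomorphism $\pi_1(S)\to\Gamma$. We fix one and lift it to a homomorphism $\pi_1(S)\to SU(1,1)$, which is possible because $\pi_1(S)$ is free. With $\widetilde S$ denoting the universal cover of $S$, set
$$Y=(\widetilde S\times\PP^m)/\pi_1(S),\qquad D=(\widetilde S\times\ball)/\pi_1(S),\qquad Z=D\cap\{t=0\}.$$
Thus $Y$ has dimension $n$. It is the projectivization of a holomorphic vector bundle on $S$, so it is K\"ahler over $\{|t|<3/2\}$. A local lift of $S$ to $\widetilde S$ gives a local trivialization of $Y$ with fiber coordinate $w$, which we call a flat chart. In two overlapping flat charts the coordinates $w$ differ by a locally constant element of $SU(1,1)$.

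\begin{lemma}\label{rigid}
Let $V$ be a connected open set with $Z\subset V\subset D$. Then every holomorphic function $f$ on $V$ satisfies
\begin{equation}\label{horizontal}
df\wedge dt\wedge dw_1\wedge\dots\wedge dw_m=0
\end{equation}
in every flat chart.
\end{lemma}

\begin{pf}
Let $\widetilde B\subset\widetilde S$ and $\widetilde V\subset\widetilde S\times\ball$ be the preimages of $B$ and $V$. Since $\pi_1(B)=\pi_1(S)$, the set $\widetilde B$ is connected. Each of the five lines is simply connected, so $\widetilde B$ is a locally finite union of compact curves. Holomorphic functions on $\widetilde B$ are therefore constant.

Now $\widetilde V$ contains $\widetilde B\times\ball$. Hence any holomorphic function $g$ on $\widetilde V$ agrees on $\widetilde B\times\ball$ with a holomorphic function $g_0(w)$ of $w\in\ball$ alone. The divisor of $t$ is reduced, so $(g-g_0(w))/t$ is again holomorphic on $\widetilde V$. Applying this repeatedly to the lift of $f$, we obtain for every $k$
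$$f=f_0(w)+t f_1(w)+\dots+t^{k-1}f_{k-1}(w)+t^k g_k,$$
with $g_k$ holomorphic on $\widetilde V$. The left side of \eqref{horizontal} is thus divisible by $t^k$ for every $k$, and so it vanishes near $Z$. A change of flat chart multiplies it by a nowhere vanishing holomorphic function. Since $V$ is connected, it vanishes on all of $V$.
\end{pf}

\section{The Levi Form Estimate}\label{levi}

Let $\Sigma=bD\cap\{t=0\}$. This is a union of five sphere bundles over lines, each of real dimension $2n-3$. The goal of this section is the following result.

\begin{proposition}\label{omega0}
There is a domain $\Omega_0\Subset Y\cap\{|t|<1\}$ with smooth connected boundary $M_0$ such that:
\begin{enumerate}
\item[(i)] $Z\subset\Omega_0\subset D$, and $M_0\cap\{t=0\}=\Sigma$;
\item[(ii)] $M_0$ is weakly pseudoconvex, and strongly pseudoconvex off $\Sigma$;
\item[(iii)] $\Omega_0$ projects onto a connected neighborhood $S_0$ of $B$. In a flat chart, the fiber $E_x$ of $\Omega_0$ over $x\in S_0$ is an ellipsoid. It depends smoothly on $x\notin B$, converges to $\ball$ as $x$ approaches $B$, and shrinks to a point as $x$ approaches a point of $bS_0$.
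\end{enumerate}
\end{proposition}

On $S^*$ we use local coordinates $(z,\tau)$ with $\tau=\log t$, and we put $v=\log|t|^2=\tau+\bar\tau$. A $(1,0)$ vector at a point of $D$ over $S^*$ has components $\xi=(\xi_z,\xi_\tau,\xi_w)$ in a flat chart. We write
$$\|\xi\|^2=|\xi_z|^2+|\xi_w|_w^2.$$
Estimates over a compact subset of $S^*$ refer to a fixed finite cover by relatively compact charts, and they are uniform in $w\in\ball$.

Let $F$ be the smooth equivariant map to $\Delta$ given by Lemma~\ref{Fexists}. It is defined on the preimage of $S^*$ in $\widetilde S$, and it is harmonic on each fiber of $t$. By invariance, $G(w,F)$ is a function on the part of $D$ over $S^*$. Set
$$a=\frac{|F_z|}{1-|F|^2},\qquad b=\frac{|F_{\bar z}|}{1-|F|^2}.$$
By Lemma~\ref{Fexists}, every curve $C_t$ has a point where $b>a$.

\begin{lemma}\label{fiberwise}
There is a smooth real function $\psi$ on $S^*$ such that $u=G(w,F)+\psi$ has the following property. Over each compact subset of $S^*$ there is $c>0$ with
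$$\Levi_u(\xi)\geq c\,\|\xi\|^2\qquad\text{whenever }\xi_\tau=0.$$
\end{lemma}

\begin{pf}
Write $(b-a)_+=\max(b-a,0)$. The expression $\nu=(b-a)_+^2\,i\,dz\wedge d\bar z$ defines a continuous nonnegative form on each $C_t$ that is not identically zero. Fix $t$, and choose a smooth form $\nu'$ on $C_t$ with $0\leq\nu'\leq\nu$ and positive integral. Let $\omega$ be an area form with the same integral, and solve $i\partial\dbar\psi=\omega-\nu'$ on $C_t$. Then
\begin{equation}\label{psi}
\psi_{z\bar z}+(b-a)_+^2>0
\end{equation}
on $C_t$. If $\psi$ is extended smoothly, \eqref{psi} remains true on nearby fibers. It involves only derivatives along the fibers and is preserved by convex combinations. A partition of unity in the variable $t$ therefore gives a function $\psi$ satisfying \eqref{psi} on all of $S^*$.

For $\xi_\tau=0$, Lemma~\ref{computation} gives
$$\Levi_u(\xi)\geq\big(|\xi_w|_w-a'|\xi_z|\big)^2+\big(\psi_{z\bar z}+(b-a)_+^2\big)|\xi_z|^2$$
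for some $a'$ with $0\leq a'\leq a$. Over a compact set, $a$ is bounded above and the left side of \eqref{psi} is bounded below by a positive constant. The lemma follows.
\end{pf}

We have no control of $F$, $\psi$, or $c$ as $t\to0$. We compensate by adding to $u$ a sufficiently steep function of $v$.

\begin{lemma}\label{steep}
There are numbers $1>\eps_1\geq\eps_2\geq\dots>0$ with the following property. Let $\ell(v)$ be a smooth function, and consider a point of $D$ at which $-j\leq v\leq0$ and
\begin{equation}\label{ellcond}
\ell'\geq\frac1{\eps_j},\qquad \ell''\geq-\eps_j\,(\ell')^2 .
\end{equation}
Then $\Phi=u+\ell(v)$ has $\partial\Phi\neq0$ at this point, and $\Levi_\Phi(\xi)>0$ for every $\xi\neq0$ with $\partial\Phi(\xi)=0$.
\end{lemma}

\begin{pf}
In a flat chart,
\begin{equation}\label{usplit}
u=-\log(1-|w|^2)+\phi(z,\tau,w),
\end{equation}
where $\phi$ is smooth up to $|w|=1$. Only $\phi$ depends on $\tau$. By \eqref{ballineq} and Lemma~\ref{fiberwise}, there are constants $c,C>0$ depending on $j$ such that, for $-j\leq v\leq0$ and all $\xi$,
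\begin{align*}
|\partial u(\xi)|&\leq C\big(\|\xi\|+|\xi_\tau|\big),\\
\Levi_u(\xi)&\geq c\|\xi\|^2-C|\xi_\tau|\big(\|\xi\|+|\xi_\tau|\big).
\end{align*}
Suppose $\eps_j\leq1/(2C)$. Then $|\Phi_\tau|\geq\ell'-C>0$, so $\partial\Phi\neq0$. If $\partial\Phi(\xi)=\partial u(\xi)+\ell'\xi_\tau$ vanishes, then
$$|\xi_\tau|\leq\frac{2C}{\ell'}\,\|\xi\|\leq2C\eps_j\|\xi\|\leq\|\xi\|.$$
In particular $\|\xi\|>0$ unless $\xi=0$. Since $v$ is pluriharmonic,
$$\Levi_\Phi(\xi)=\Levi_u(\xi)+\ell''|\xi_\tau|^2\geq\big(c-4C^2\eps_j-4C^2\eps_j\big)\|\xi\|^2 .$$
It suffices to take $\eps_j<c/(8C^2)$ as well, and to make the sequence decreasing.
\end{pf}

\begin{pf}[Proof of Proposition~\ref{omega0}]
Let $\delta$ be a smooth function on $Y$ that is positive on $D$, negative outside $\overline D$, and has $d\delta\neq0$ on $bD$. By \eqref{usplit}, the function $\delta e^u$ is smooth and positive on $\overline D\cap\{t\neq0\}$. Extend it to a smooth positive function $g$ on $Y\cap\{t\ne0\}$.

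For $j\geq1$ and $v\leq0$, put $K_j=2j^2/\eps_j$ and
$$\chi_j(v)=\begin{cases}\exp\big(-K_j/(v+j)\big)&\text{if }v>-j,\\ 0&\text{if }v\leq-j.\end{cases}$$
For $-j<v\leq0$ we have
\begin{equation}\label{chij}
\frac{\chi_j'}{\chi_j}=\frac{K_j}{(v+j)^2}\geq\frac1{\eps_j},\qquad
\frac{\chi_j\chi_j''}{(\chi_j')^2}=1-\frac{2(v+j)}{K_j}\geq1-\eps_j .
\end{equation}
The function $\chi_j(v)g$ vanishes near $\{t=0\}$, so it is smooth on the compact set $Y\cap\{|t|\leq1\}$. For $j\geq2$, choose $c_j>0$ so small that both $c_j\chi_j(v)g$ on this set and $c_j\chi_j$ on $(-\infty,0]$ have $C^j$ norm at most $2^{-j}$. Choose $c_1$ so large that $c_1\chi_1(0)e^\psi>1$ on $\{|t|=1\}$. Define
$$\chi=\sum_{j\geq1}c_j\chi_j,\qquad \ell=\log\chi,\qquad \rho=\chi(v)\,g-\delta .$$
Then $\chi$ is smooth and positive, $\rho$ is smooth on $Y\cap\{|t|\leq1\}$, and $\rho+\delta$ vanishes to infinite order along $\{t=0\}$.

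We check \eqref{ellcond} for $-j<v\leq-j+1$. Only the terms with index $i\geq j$ contribute there, and they have $\eps_i\leq\eps_j$. By \eqref{chij}, $\chi'\geq\chi/\eps_j$. By \eqref{chij} and the Cauchy--Schwarz inequality,
$$\chi''\geq(1-\eps_j)\sum_{i\geq j}c_i\frac{(\chi_i')^2}{\chi_i}\geq(1-\eps_j)\frac{(\chi')^2}{\chi}.$$
These are the two inequalities in \eqref{ellcond}.

Where $t\neq0$, the function $\rho$ is positive outside $D$, and it equals $\delta(e^{u+\ell}-1)$ in $D$. By Lemma~\ref{steep}, $\{\rho=0\}$ is smooth and strongly pseudoconvex there. Along $\{t=0\}$, the function $\rho$ agrees with $-\delta$ to infinite order. Hence $\{\rho=0\}$ meets $\{t=0\}$ exactly in $\Sigma$, is smooth at the points of $\Sigma$, and has the same Levi form there as $bD$. This form is semidefinite, because $bD$ is $\{|w|=1\}$ in a flat chart. Since $u\geq\psi$, the choice of $c_1$ makes $\rho$ positive on $\{|t|=1\}$.

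The fiber of $\{\rho<0\}$ over $x\in B$ is $\ball$. Over $x\notin B$ it is
$$\{w\ :\ G(w,F(x))<-\psi(x)-\ell(v)\},$$
which is an ellipsoid when $\psi+\ell<0$ and is empty otherwise. Let $S_0$ be the component containing $B$ of the open set over which the fiber is nonempty, and let $\Omega_0$ be the part of $\{\rho<0\}$ over $S_0$. It is the component of $\{\rho<0\}$ that contains $Z$, so (i) and (ii) hold. Part (iii) follows from the description of the fibers and the smoothness of $\rho$. Finally, $M_0$ is the closure of a bundle over $S_0$ whose fibers are spheres of dimension $2m-1\geq1$, so it is connected.
\end{pf}

\section{Holomorphic Functions}\label{hol}

By Lemma~\ref{rigid}, all holomorphic functions on $\Omega_0$ satisfy the differential equation \eqref{horizontal}. We now enlarge $\Omega_0$ slightly, so that this equation becomes singular at an interior point.

\begin{proposition}\label{omega}
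There exist a K\"ahler manifold $Y'$ containing $\overline\Omega_0$ with its given complex structure, and a domain $\Omega$ with $\Omega_0\subset\Omega\Subset Y'$, such that:
\begin{enumerate}
\item[(i)] The boundary $M$ of $\Omega$ is smooth and connected, coincides with $M_0$ near $\Sigma$, and is strongly pseudoconvex off $\Sigma$;
\item[(ii)] Every holomorphic function on $\Omega$ is constant.
\end{enumerate}
\end{proposition}

\begin{pf}
\noindent{\bf Step 1: coordinates.} The holomorphic vector field $\partial/\partial z$ of a flat chart cannot be complex tangent to $M_0$ on an open subset of $M_0\setminus\Sigma$. If it were, its integral curves would be complex curves in a strongly pseudoconvex hypersurface. Choose $P\in M_0\setminus\Sigma$ at which it is not complex tangent.

Let $r$ be a strictly plurisubharmonic defining function near $P$, and let $\zeta_1$ be its Levi polynomial at $P$. Then $\partial\zeta_1/\partial z\neq0$ at $P$. Hence $\zeta_1$, together with
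$$\zeta_2=t-t(P),\qquad \zeta_{2+j}=w_j-w_j(P)\quad(1\leq j\leq m),$$
forms a holomorphic coordinate system. In these coordinates,
\begin{equation}\label{taylor}
r=2\re\zeta_1+H(\zeta)+O(|\zeta|^3)
\end{equation}
with $H$ a positive definite Hermitian form, and \eqref{horizontal} reads $\partial f/\partial\zeta_1=0$. Fix a coordinate ball $U$ about $P$ so small that $\re\zeta_1<0$ on $(\overline U\cap\overline\Omega_0)\setminus\{P\}$.

\smallskip\noindent{\bf Step 2: a new complex structure.} The function
$$\theta(\zeta_1)=\exp\big(-(-\zeta_1)^{-1/2}\big)$$
is holomorphic for $\re\zeta_1<0$. It is smooth on the closed half-plane and vanishes to infinite order at $0$. Extend it to a smooth function on $\C$, and define new smooth coordinates on $U$ by
$$y_1=\zeta_1,\qquad y_j=\zeta_j+\theta(\zeta_1)^j\quad(2\leq j\leq n).$$
They are holomorphic where $\re\zeta_1<0$. Remove from $Y$ the compact set $bU\cap\{\re\zeta_1\geq0\}$, which is disjoint from $\overline\Omega_0$. On what remains, declare the coordinates $y$ to be holomorphic on $U$, and keep the old complex structure outside $U$. The two structures agree near every remaining point of $bU$, so we obtain a complex manifold. Its complex structure agrees with the old one to infinite order at all points of $\overline\Omega_0$.

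Near $\overline U$, write the K\"ahler form of $Y$ as $i\partial\dbar\varphi$. On $U$, replace it by $i\partial\dbar\varphi$ computed in the new structure. This does not change the form where $\re\zeta_1\leq0$. We thus have a closed $(1,1)$ form that is positive on $\overline\Omega_0$. Let $Y'$ be a neighborhood of $\overline\Omega_0$ on which it is positive.

\smallskip\noindent{\bf Step 3: pushing the boundary past $P$.} Since $\theta$ is flat at $0$, the expansion \eqref{taylor} also holds with $y$ in place of $\zeta$. Therefore $r$ is strictly convex, with $dr\neq0$, on a small closed ball $\overline{U'}\subset U\cap Y'$ about $P$ in the coordinates $y$. Choose $\sigma>0$ so small that $\{r\leq0,\ \re y_1\geq-\sigma\}$ does not meet $bU'$. Let $\kappa\geq0$ be a cutoff function with $\kappa(P)>0$ and compact support in $U'\cap\{\re y_1>-\sigma/2\}$. For small $\eps>0$, the function $r-\eps\kappa$ is still strictly convex with nonvanishing differential. Put
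\begin{equation}\label{cap}
\mathcal C=\{y\in U'\ :\ r<\eps\kappa,\ \re y_1>-\sigma\},\qquad\Omega=\Omega_0\cup\mathcal C .
\end{equation}
Then (i) holds, and $P\in\Omega$.

\smallskip\noindent{\bf Step 4: the functions.} Let $f$ be holomorphic on $\Omega$. By Lemma~\ref{rigid}, $\partial f/\partial\zeta_1=0$ on $\Omega_0\cap U$. In the coordinates $y$ this says
\begin{equation}\label{ode}
\frac{\partial f}{\partial y_1}+\sum_{j=2}^n j\,\theta(y_1)^{j-1}\theta'(y_1)\,\frac{\partial f}{\partial y_j}=0 .
\end{equation}
All the derivatives $\partial f/\partial y_j$ are holomorphic on a polydisc centered at $y=0$. By the identity theorem, \eqref{ode} holds on the half of this polydisc where $\re y_1<0$.

Fix $y_2,\dots,y_n$ and let $y_1$ tend to $0$ through negative real values. In the list
$$1,\quad\theta\theta',\quad\theta^2\theta',\quad\dots,\quad\theta^{n-1}\theta',$$
the quotient of each function by the preceding one vanishes to infinite order. A holomorphic function of $y_1$ that is not identically zero vanishes only to finite order. Hence, if some coefficient $\partial f/\partial y_j$ were not identically zero in $y_1$, the first such term in \eqref{ode} would dominate all the later ones. This is impossible, so $df=0$ near $P$. Since $\Omega$ is connected, $f$ is constant.
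\end{pf}

\section{CR Functions and the Range of $\dbarb$}\label{range}

\begin{lemma}\label{CR}
Every CR function $f\in L^2(M)$ is constant.
\end{lemma}

\begin{pf}
By Theorem~\ref{lewy}, $f$ is the boundary value on $M\setminus\Sigma$ of a function $\tilde f$ that is holomorphic on a one-sided neighborhood of $M\setminus\Sigma$. We extend $\tilde f$ to $\Omega$ in three stages.

First, the slices $\{y_1=\text{const}\}$ of the cap $\mathcal C$ in \eqref{cap} are bounded convex domains in $\C^{n-1}$ whose boundaries lie in $M$. Since $n-1\geq2$, Hartogs' theorem with a parameter extends $\tilde f$ to $\mathcal C$. In particular, $\tilde f$ is now holomorphic on a one-sided neighborhood $W\subset\Omega_0$ of $M_0\setminus\Sigma$.

Second, consider the set $A$ of points $x\in S_0\setminus B$ such that $\tilde f$ extends holomorphically from a neighborhood of the boundaries of the fibers to the whole of $E_{x'}$, jointly in $(x',w)$, for $x'$ near $x$. This set is open. It is not empty, because the fibers over points near $bS_0$ are contained in $W$ by Proposition~\ref{omega0}(iii). To see that it is closed in $S_0\setminus B$, let $x$ be a limit point. Choose a connected neighborhood $N$ of $x$ and an ellipsoid $E$ such that $\overline E\subset E_{x'}$ and $E_{x'}\setminus E\subset W$ for all $x'\in N$. The Cauchy--Szeg\H o integral of $\tilde f$ over $bE$ is holomorphic on $N\times E$. It agrees with $\tilde f$ near $bE$ over the open set $N\cap A$, and hence over all of $N$. Thus $x\in A$. As $S_0\setminus B$ is connected, $\tilde f$ extends to $\Omega_0\setminus Z$.

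Third, we work near $B$, where $M=M_0$. Apply the Cauchy--Szeg\H o formula on slightly shrunken copies of the ellipsoids $E_x$, $x\notin B$, and pass to the limit in the sense of distributions. This shows that, for almost every $x$, the function $\tilde f(x,\cdot)$ is the Cauchy--Szeg\H o integral of $f|_{bE_x}$. The ellipsoids converge to $\ball$ as $x$ approaches $B$. Therefore
$$\int_{E_x}|\tilde f|^2\leq C\int_{bE_x}|f|^2$$
with a constant independent of $x$ near $B$. Integrating in $x$ shows that $\tilde f$ is square integrable near $Z$, so it extends holomorphically across the hypersurface $Z$.

The extensions to $\Omega_0$ and to $\mathcal C$ agree on the convex set $\Omega_0\cap\mathcal C$, since they agree near $M_0$. They define a holomorphic function on $\Omega$, which is constant by Proposition~\ref{omega}. Hence $f$ is constant almost everywhere on $M$.
\end{pf}

\begin{lemma}\label{notclosed}
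The operator $\dbarb$ on functions does not have closed range in $H^s(M)$ for any $s\geq0$, nor in $C^\infty(M)$. The same holds for $\dbar$ in $H^s(\Omega)$ and $C^\infty(\overline\Omega)$.
\end{lemma}

\begin{pf}
By Lemma~\ref{CR}, the kernel of $\dbarb$ in each of these spaces consists of the constants. If the range were closed in one of them, the open mapping theorem would give an integer $s$ and a constant $C$ such that
\begin{equation}\label{poincare}
\inf_{c\in\C}\|f-c\|_{L^2(M)}\leq C\,\|\dbarb f\|_{H^s(M)}\qquad\text{for all }f\in C^\infty(M).
\end{equation}
Take a strongly pseudoconvex point of $M$, local holomorphic coordinates $\zeta$ centered at it, and a Levi polynomial $h$ with $h(0)=0$ and $\re h\leq-c_0|\zeta|^2$ on $\overline\Omega$ near the point. Let $\kappa$ be a cutoff function of small support that equals $1$ near the point, and put $f_k=\kappa e^{kh}$.

On the support of $d\kappa$, $\re h$ is bounded above by a negative constant. The right side of \eqref{poincare} therefore decays exponentially as $k\to\infty$. All the $f_k$ vanish on a fixed open subset of $M$, so the left side is at least a fixed multiple of $\|f_k\|_{L^2(M)}$. Since $|f_k|$ is bounded below on $\{|\zeta|\leq1/k\}$, this norm is at least a multiple of $k^{-n}$. This contradicts \eqref{poincare}.

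The same functions give the statement for $\dbar$, whose kernel consists of the constants by Proposition~\ref{omega}.
\end{pf}

\begin{pf}[Proof of the Main Theorem]
Parts (i) and (ii) follow from Propositions~\ref{omega0} and~\ref{omega}. Part (iii) is Lemma~\ref{CR}, and part (iv) is Lemma~\ref{notclosed}. For (v), the $\dbarb$-closed $(0,1)$ forms make up a closed subspace in each topology, and by (iv) the exact forms are not closed in it. The quotient is therefore not Hausdorff. If it were finite dimensional, the open mapping theorem would imply that the range of $\dbarb$ is closed, contrary to (iv).
\end{pf}

\section{Harmonic Maps}\label{harm}

In the following statement, existence is due to Eells and Sampson \cite{EellsSampson}, uniqueness to Hartman \cite{Hartman}, the assertion on the rank to Sampson \cite{Sampson}, and smooth dependence to Eells and Lemaire \cite{EellsLemaire}.

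\begin{theorem}\label{harmonic}
Let $C$ be a compact Riemann surface, $R$ a compact hyperbolic surface, and $p:C\to R$ a continuous map that is surjective on fundamental groups. Then $p$ is homotopic to exactly one harmonic map. The differential of this map has rank two at some point, and the map depends smoothly on the complex structure of $C$.
\end{theorem}

\begin{lemma}\label{Fexists}
There is a smooth map $F:\widetilde S\setminus\widetilde B\to\Delta$, equivariant for $\pi_1(S)\to\Gamma$, that is harmonic on each fiber of $t$. Each of these fibers contains a point where $|F_{\bar z}|>|F_z|$.
\end{lemma}

\begin{pf}
Since $R$ is aspherical, the homomorphism $\pi_1(S)\to\Gamma$ is induced by a continuous map $p:S\to R$. Since $\pi_1(S)$ is free, $p$ factors up to homotopy through a graph. Thus $p|_{C_t}$ has degree zero for $t\neq0$. It is also surjective on fundamental groups.

Let $h_t:C_t\to R$ be the harmonic map homotopic to $p|_{C_t}$. By Theorem~\ref{harmonic}, the maps $h_t$ together form a smooth map on $S^*$. Lifting a homotopy from $p|_{C_t}$ to $h_t$ gives an equivariant lift of $h_t$ to the preimage of $C_t$ in $\widetilde S$. This preimage is connected, so two equivariant lifts differ by a central element of $\Gamma$. The center of $\Gamma$ is trivial. The lifts are therefore unique, and they fit together into a smooth map $F$.

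The Jacobian of $h_t$ is a positive multiple of $|F_z|^2-|F_{\bar z}|^2$. Its integral is zero because $h_t$ has degree zero, and it is not identically zero by Theorem~\ref{harmonic}. Hence it is negative somewhere.
\end{pf}

\section{Details of the Levi Form Computation}\label{comp}

The next inequality is a quantitative form of the plurisubharmonicity proved in \cite{DO85,Seo}.

\begin{lemma}\label{computation}
Let $F(z)$ be a harmonic map into $\Delta$ with its Poincar\'e metric, and let $a$ and $b$ be as in Section~\ref{levi}. At each point $(z,w)$ there is a number $a'$ with $0\leq a'\leq a$ such that
$$\Levi_{G(w,F)}(\xi_z,\xi_w)\geq\big(|\xi_w|_w-a'|\xi_z|\big)^2+(b-a)_+^2\,|\xi_z|^2 .$$
\end{lemma}

\begin{pf}
The function $G$, the metric of $\ball$, and the numbers $a$ and $b$ are invariant under $SU(1,1)$. We may thus assume that $F=0$ at the point in question, so that $a=|F_z|$ and $b=|F_{\bar z}|$ there. The harmonic map equation
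$$F_{z\bar z}+\frac{2\bar F}{1-|F|^2}\,F_zF_{\bar z}=0$$
then gives $F_{z\bar z}=0$ at the point. Expanding in powers of $F$,
$$G(w,F)=-\log(1-|w|^2)+|F|^2-2\re(w_1\bar F)-\re(w_1^2\bar F^2)+O(|F|^3).$$
Write $\xi=\xi_z$ and $\eta=\xi_w$. We obtain
$$\Levi_{G(w,F)}(\xi,\eta)=|\eta|_w^2-2\re\big(\eta_1\overline{F_z\xi}\big)+\Big(a^2+b^2-2\re\big(w_1^2\,\overline{F_zF_{\bar z}}\big)\Big)|\xi|^2 .$$
Let $q=|w_1|^2$. By \eqref{ballineq}, $|\eta_1|\leq(1-q)|\eta|_w$. Hence
\begin{align*}
\Levi_{G(w,F)}(\xi,\eta)&\geq|\eta|_w^2-2a(1-q)\,|\eta|_w|\xi|+(a^2+b^2-2abq)\,|\xi|^2\\
&=\big(|\eta|_w-a(1-q)|\xi|\big)^2+\big((b-aq)^2+2a^2q(1-q)\big)|\xi|^2 .
\end{align*}
Since $0\leq q<1$, we have $(b-aq)^2\geq(b-a)_+^2$. The lemma follows with $a'=a(1-q)$.
\end{pf}

\end{document}
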